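\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bbS}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\fin}{f_{\rm in}}
\DeclareMathOperator{\Div}{Div}

\title{A Prodi--Serrin criterion for the non-cutoff Boltzmann equation}
\author{Claude}
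\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a criterion of Prodi--Serrin type for the spatially inhomogeneous non-cutoff Boltzmann equation in three dimensions, for all $-3<\gamma<1$ and $0<s<1$. A smooth solution of any size remains bounded, with rapid decay in velocity, while one norm $L^p_tL^q_xL^r_v$ on the critical line $1/p+3/q=1$ is finite. No pointwise bound on the hydrodynamic quantities is assumed, from above or below. For inverse power laws with $0\le\gamma\le 3/4$ in the whole space, the condition is that the mass density belongs to $L^{1/(1-\gamma)}_tL^{3/\gamma}_x$, a space invariant under both scalings of the equation. We deduce continuation criteria and, for soft potentials, short-time existence for large unbounded data in weighted Lebesgue spaces. The proof obtains a Strichartz-type estimate that tolerates grazing collisions by applying Serre's determinant inequality at all velocity scales at once.
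\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann equation governs the density $f(t,x,v)\ge0$ of a dilute gas at position $x\in\Omega$ and velocity $v\in\R^3$. In this paper $\Omega$ is $\R^3$ or $\T^3$, and the equation is
\begin{equation}\label{e:boltzmann}
\cT f:=(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad f(0)=\fin,
\end{equation}
where
\[
Q(f,f)(v)=\int_{\R^3}\int_{\bbS}\big(f(w')f(v')-f(w)f(v)\big)B\dd\sigma\dd w,
\qquad v',w'=\frac{v+w}2\pm\frac{|v-w|}2\sigma .
\]
With $\theta$ the angle between $\sigma$ and $v-w$, we take the non-cutoff kernel
\begin{equation}\label{e:B}
B=|v-w|^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{-2-2s},\qquad -3<\gamma<1,\quad 0<s<1.
\end{equation}
The repulsive potential $|x|^{-1/s}$ corresponds to $\gamma=1-4s$. After the usual symmetrization, we may assume that \eqref{e:B} holds for $\theta\le\pi/2$ and that $b$ vanishes for larger angles.

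It is not known whether large smooth solutions of \eqref{e:boltzmann} can become singular. Henderson, Snelson, and Tarfulea \cite{HST} built local solutions with polynomial decay in $v$. Combining these with the estimates of Imbert and Silvestre \cite{IS}, they showed that, when $\gamma+2s\in[0,2]$, a solution persists as long as its mass, energy, and entropy densities stay under control. To our knowledge, this criterion and all its later refinements require a bound that is uniform in $x$. For the Navier--Stokes equations, by contrast, the theorem of Prodi and Serrin \cite{Prodi,Serrin} asks only that one scale-invariant space-time integral be finite. Our purpose is to prove such a theorem for \eqref{e:boltzmann}.

The equation has two scaling symmetries,
\begin{equation}\label{e:scaling}
f\mapsto a f(at,ax,v)\qquad\text{and}\qquad f\mapsto a^{3+\gamma}f(t,ax,av).
\end{equation}
The first preserves the norm of $L^p_tL^q_xL^r_v$ when $1/p+3/q=1$. The second preserves it when $d=3/q$, where
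\[
d:=3+\gamma-\frac3r .
\]
We call $(p,q,r)$ \emph{admissible} if
\begin{equation}\label{e:adm}
\frac1p+\frac3q=1,\qquad 4\le q\le\infty,\qquad 1\le r<q,\qquad d\ge\frac3q,\qquad\text{and}\quad d>\frac{1+4s}q\ \text{ if } q<\infty .
\end{equation}
The last condition is redundant for $s<1/2$. Admissible triples with $q<\infty$ exist for every $\gamma$ and $s$. We put
\[
\ell=d-\frac3q\quad\text{if }\Omega=\R^3,\qquad\qquad \ell=d\quad\text{if }\Omega=\T^3 .
\]
Let $\vv=(1+|v|^2)^{1/2}$ and $\|f\|_{L^{n,m}}=\|\vv^mf\|_{L^n(\Omega\times\R^3)}$. A \emph{smooth solution} on $[0,T)$ is a nonnegative solution that is $C^\infty$ in time with values in the Schwartz class of $\Omega\times\R^3$. Nothing is assumed about it as $t\to T$.

\begin{theorem}\label{t:main}
Let $(p,q,r)$ be admissible, let $f$ be a smooth solution on $[0,T)$, and set
\[
\lambda(t)=\|\vv^\ell f(t)\|_{L^q_xL^r_v}^p .
\]
For $2\le n<\infty$ and $m$ sufficiently large depending on $n$, the exponents, and the kernel, there is $C$, independent of $f$ and $T$, such that
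\begin{equation}\label{e:Ln}
\|f(t)\|_{L^{n,m}}\le C\exp\Big(Ct+C\int_0^t\lambda\Big)\|\fin\|_{L^{n,m}} .
\end{equation}
The term $Ct$ can be dropped when $\Omega=\R^3$. If $T<\infty$ and $\int_0^T\lambda<\infty$, then
\begin{equation}\label{e:bounded}
\sup_{0\le t<T}\|f(t)\|_{L^{\infty,m}}<\infty\qquad\text{for every } m\ge0 .
\end{equation}
\end{theorem}

There is no smallness assumption, and vacuum is allowed. When $\gamma\ge0$ one can take $r=1$, so that the hypothesis concerns a single macroscopic quantity. On the torus this is the collision frequency $\int\vv^\gamma f\dd v$. Often the mass density $\rho=\int f\dd v$ is enough.

\begin{theorem}\label{t:density}
Let $f$ be a smooth solution on $[0,T)$, with $T<\infty$. Each of the following implies \eqref{e:bounded}.
\begin{enumerate}[(a)]
\item $\Omega=\R^3$, $0\le\gamma\le3/4$, $s<1/2$, and $\rho\in L^{1/(1-\gamma)}\big(0,T;L^{3/\gamma}(\R^3)\big)$.
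\item $\rho\in L^3(0,T;L^\infty(\Omega))$, with $0\le\gamma<1$ if $\Omega=\R^3$, and $0\le\gamma\le1/2$ if $\Omega=\T^3$.
\item $\Omega=\R^3$, $\gamma\le-1$, and $f$ is bounded.
\end{enumerate}
\end{theorem}

The norm in (a) is the only $L^p_tL^q_x$ norm of $\rho$ that is invariant under both maps in \eqref{e:scaling}. This case covers the potentials $|x|^{-k}$ with $4\le k\le16$. Part (c) says that, for very soft potentials, the velocity tails cannot fatten in finite time unless $f$ itself becomes unbounded.

Known regularity and existence results turn \eqref{e:bounded} into a continuation statement.

\begin{corollary}\label{c:cont}
Assume that $\gamma<0$, or that $\Omega=\T^3$ and $\gamma+2s\le2$. Let $f$ be a smooth solution on $[0,T)$, $T<\infty$, that satisfies $\int_0^T\lambda<\infty$ or one of the conditions of Theorem \ref{t:density}. Then $f$ can be continued beyond $T$.
\end{corollary}

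For $q=n$, estimate \eqref{e:Ln} closes on itself. The lifespan is therefore controlled by a Lebesgue norm of the data with a finite exponent.

\begin{theorem}\label{t:Ln}
Let $4\le n<\infty$ satisfy $n(3+\gamma)>\max\{6,4+4s\}$, and let $m$ be sufficiently large. There is $c>0$ such that the following holds for $0\le\fin\in L^{n,m}$ and $T_0=\min\{1,c\|\fin\|_{L^{n,m}}^{-n/(n-3)}\}$.
\begin{enumerate}[(i)]
\item Any smooth solution on $[0,T)$ with datum $\fin$ and $T\le T_0$ satisfies \eqref{e:bounded}.
\item If $\gamma<0$ and $\Omega=\T^3$, then \eqref{e:boltzmann} has a distributional solution $0\le f\in L^\infty(0,T_0;L^{n,m})$.
\end{enumerate}
\end{theorem}

Every inverse power law with $\gamma\ge-1$ allows $n=4$. The mass density of such data may be unbounded in every open set.

Several questions remain, besides global regularity itself. We expect Theorem \ref{t:main} to hold for all $q>3$, and without the last condition in \eqref{e:adm}. For $\gamma\ge0$ and $\Omega=\R^3$ we obtain \eqref{e:bounded}, but we do not prove bounds on derivatives: the results we quote in that range need a uniformly positive density. We make no claim of uniqueness in Theorem \ref{t:Ln}(ii).

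\subsection{Related work}

The results closest to ours fall into four groups.

\begin{itemize}
\item \textbf{Conditional regularity.} Imbert and Silvestre \cite{IS} proved $C^\infty$ estimates under pointwise hydrodynamic bounds, and asked whether those bounds can be weakened. For continuation, upper bounds on the mass and energy densities suffice \cite{HSTlower}; see \cite{HSTdecay,FRW} for further refinements. Golding, Henderson, and Silvestre \cite{GHS} propagate decay under the condition $f\in L^1_tL^{\infty,3+\gamma}$. They use it to exclude radial self-similar hydrodynamic implosions for $\gamma<-1/3$, which may be compared with Theorem \ref{t:density}(c). With cutoff, a criterion in $L^1_vL^\infty_x$ appears in \cite{HJKLP}. Singular solutions have been constructed for very hard potentials, outside \eqref{e:B}, for the Landau and cutoff Boltzmann equations \cite{BCGJVY,JSWZZ}.

\item \textbf{Homogeneous solutions.} When $f$ does not depend on $x$, $L^n$ estimates without cutoff are due to Desvillettes and Mouhot \cite{DM}, and Prodi--Serrin conditions in the variables $(t,v)$ were found in \cite{ABDL,AGL}.

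\item \textbf{Short-time existence.} Polynomially decaying Sobolev data are treated in \cite{MY,HST,HW} for soft potentials, and in \cite{LLX} for $\gamma\ge0$. For $\gamma<0$, data in $L^{\infty,m}$ are allowed in \cite{HSTrough}. That paper explains why a direct $L^n$ estimate does not close for $n<\infty$.

\item \textbf{Dispersive methods.} The kinetic Strichartz estimates \cite{CP} give small solutions in $L^3_{x,v}$ for some cutoff kernels \cite{Arsenio,HJ}. These arguments estimate the gain term by itself, and that term is infinite for \eqref{e:B}. We rely instead on Serre's compensated integrability \cite{Serre1,Serre2}. Serre applied it to the mass-momentum tensor of $f$. Wang \cite{Wang} recently used it for the Vlasov--Poisson system, together with a lower bound on the determinant like the one in Lemma \ref{l:serre}.
\end{itemize}

\subsection{Proof ideas}

Let $G=(\vv^mf)^n$. As in \cite{DM}, collisions dissipate $\iint G$ and also produce it, at the rate $\iiint|v-w|^\gamma f(w)G(v)$. Since the collision frequency is not bounded in $x$, Gr\"onwall's inequality does not apply.

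Production and dissipation are both linear in $f(w)$, so we compare them for each $w$ separately. This is why no lower bound on $f$ is needed. Dissipation wins unless $G$ is spread over a cube of velocities whose side is a fixed fraction of $|v-w|$. A gas with such a spread of velocities disperses. Serre's inequality, applied to the moments of $G$ on the cube, expresses this as a bound in $L^{4/3}_{t,x}$. Duality leads to the restriction $q\ge4$.

Serre's inequality involves $\cT G$ only through four smooth velocity averages, so it tolerates a diffusion in $v$. The main difficulty is to sum over cubes of all sizes and positions without loss, as the critical exponents require. We add up the test functions of all the cubes to form one multiplier $\Phi(v)$. By placing each of them where few collision partners are found, we make $\Phi$ bounded. A Hardy inequality then shows that the effect of collisions on $\int\Phi G\dd v$ is controlled by the dissipation, however large the diffusion coefficient is. This needs a H\"older exponent larger than $s$ for $\Phi$, which is the source of the last condition in \eqref{e:adm}.

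Large velocities are handled by the Povzner-type gain from a high polynomial weight, which also underlies \cite{LLX,GHS}. Finally, we pass from $L^n$ to $L^\infty$ by a De Giorgi iteration with polynomial barriers, as in \cite{AMSY}. There, Serre's inequality takes the place of the averaging lemma.

\subsection{Outline of the paper}

Section \ref{s:prelim} recalls the geometry of collisions and Serre's inequality. In Section \ref{s:main} we state our estimates on $Q$ and derive all the results from them. Those estimates are proved in Section \ref{s:Q}, and the Hardy inequality in the appendix.

\section{Preliminaries and known results}\label{s:prelim}

\subsection{Collisions with a fixed partner}

Fix $w\in\R^3$, and let $\vt=\theta/2\in[0,\pi/4]$. In polar coordinates about $w$,
\[
v=w+R\omega,\qquad v'=w+R\cos\vt\,\omega',
\]
where $\vt$ is the angle between the unit vectors $\omega$ and $\omega'$. We also set $v''=w+R\cos^2\vt\,\omega$, and write $u,u',u''$ for the values of a function $u$ at $v,v',v''$. Note that $|v-v'|=R\sin\vt$ and $|v-v''|=R\sin^2\vt$. The collision measure is
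\[
\dd\Sigma_w:=B\dd\sigma\dd v=R^{2+\gamma}\beta(\vt)\dd R\dd\omega\dd\omega',\qquad \beta(\vt)=4\cos\vt\,b(\cos2\vt)\approx\vt^{-2-2s}.
\]
In this notation,
\begin{equation}\label{e:weak}
\int Q(f,f)\varphi\dd v=\int f(w)\int f(v)(\varphi'-\varphi)\dd\Sigma_w\dd w .
\end{equation}

We use three standard changes of variables (compare \cite{ADVW}). The substitution $(R,\omega,\omega')\mapsto(R\cos\vt,\omega',\omega)$ gives
\begin{equation}\label{e:regular}
\int H(v,v',\vt)\dd\Sigma_w=\int H(v',v'',\vt)\cos^{3+\gamma}\vt\dd\Sigma_w ,
\end{equation}
and $1/4\le\cos^{3+\gamma}\vt\le1$. Next, for fixed $v'$, the point $v$ ranges over a disc centered at $v'$ in the plane orthogonal to $v'-w$. The measure is symmetric under $v\mapsto2v'-v$, and
\begin{equation}\label{e:plane}
\dd\Sigma_w\lesssim|v'-w|^{\gamma+2s}|v-v'|^{-2-2s}\dd\mathcal H^2(v)\dd v' .
\end{equation}
Finally, for fixed $v$, polar coordinates about $v$ and rotation invariance give
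\begin{equation}\label{e:singular}
\iint H(v',\vt)B\dd\sigma\dd w=\iint H(w,\vt)(\sin\vt)^{-3-\gamma}B\dd\sigma\dd w .
\end{equation}

For $u$ Lipschitz, with $u$ and $\nabla u$ rapidly decaying, define the finite quantities
\[
\cD_w(u)=\int(u'-u)^2\dd\Sigma_w,\qquad \cN_w(u)=\int|v-w|^\gamma u^2\dd v,\qquad D_f(u)=\int f(w)\cD_w(u)\dd w .
\]
The letter $u$ always denotes such a function. Integrals that do not converge absolutely at $\vt=0$ are first taken over $\{\vt\ge\vt_*\}$. All the substitutions above preserve $\vt$, our bounds are uniform in $\vt_*$, and we let $\vt_*\to0$ at the end without further comment.

\subsection{Compensated integrability}

\begin{theorem}[Serre \cite{Serre1,Serre2}]\label{t:serre}
Let $S$ be a bounded, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\[
\int_{\R^4}(\det S)^{1/3}\lesssim|\Div S|(\R^4)^{4/3}.
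\]
\end{theorem}

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. To a ball $O=B_c(z)$ we attach the four test functions
\[
(\psi_{O,0},\dots,\psi_{O,3})(v)=\chi(\xi)(1,\xi),\qquad \xi=(v-z)/c .
\]
Set $\hat c=c$ if $\Omega=\R^3$, and $\hat c=\min\{c,1\}$ if $\Omega=\T^3$.

\begin{lemma}\label{l:serre}
Let $I=[t_0,t_1]$, with $|I|\le1$ if $\Omega=\T^3$. Let $G\ge0$ be $C^1$ on $I\times\Omega\times\R^3$, with $G$ and $\cT G$ rapidly decaying. For $O=B_c(z)$, put
\[
M_O=\iint\psi_{O,0}G(t_0)\dd v\dd x+\sum_{i=0}^3\int_I\int_\Omega\Big|\int\psi_{O,i}\cT G\dd v\Big|\dd x\dd t .
\]
Then, for every measurable $k=k(t,x)\ge0$,
\[
\hat c\int_I\int_\Omega(kc^3)^{4/3}\Big(\frac{|\{v\in O:G\ge k\}|}{c^3}\Big)^2\dd x\dd t\lesssim M_O^{4/3}.
\]
\end{lemma}

\begin{proof}
Let $S=\int(1,\xi)\otimes(1,\xi)\chi(\xi)G\dd v$. If $E\subset B_1$ has positive measure and covariance matrix $\mathsf C$, then $\det\int_E(1,\xi)\otimes(1,\xi)\dd\xi=|E|^4\det\mathsf C$. By Chebyshev's inequality, half of $E$ lies in an ellipsoid of volume $C\sqrt{\det\mathsf C}$, so this determinant is $\gtrsim|E|^6$. Taking $E=\{\xi\in B_1:G\ge k\}$, we see that the integrand in the statement is $\lesssim(\det S)^{1/3}$.

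In the variables $t$ and $y=(x-tz)/c$ we have $\cT=\partial_t+\xi\cdot\nabla_y$, and hence $(\Div_{t,y}S)_i=\int\psi_{O,i}\cT G\dd v$. The identity for $i=0$ shows that $\int_\Omega|S(t)|\dd x\lesssim M_O$ for all $t\in I$.

If $\Omega=\R^3$, apply Theorem \ref{t:serre} to $\1_I(t)\zeta(y)S$, and let the cutoff $\zeta$ tend to $1$. This gives $\iint(\det S)^{1/3}\dd y\dd t\lesssim(c^{-3}M_O)^{4/3}$, which is the claim because $\dd x=c^3\dd y$.

If $\Omega=\T^3$, take $\zeta=1$ on one period cell, supported in that cell and its neighbors, with $|\nabla\zeta|\lesssim c$. On a time interval of length at most $1/c$, the term $S\nabla\zeta$ has mass $\lesssim c^{-3}M_O$, so the same bound holds there. It takes at most $2c/\hat c$ such intervals to cover $I$.
\end{proof}

\subsection{Dyadic cubes}

Throughout, $P$ denotes a half-open dyadic cube of velocities, with side $c_P\in2^{\mathbb Z}$ and center $v_P$. For $L\ge1$ let
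\[
P^L=B_{Lc_P}(v_P),\qquad \eta_P=\frac{c_P}{\max\{1,c_P,|v_P|\}} .
\]
We write $2O$ and $4O$ for the concentric dilates of a ball $O$.

\begin{lemma}\label{l:light}
Let $\mu$ be a probability measure on $\R^3$, and let $L\ge1$ and $\kappa,\delta>0$. Suppose that each $P$ contains a given open ball of radius $\delta c_P$. Then there are balls $O_P$ of radius $\delta c_P/8$, with $4O_P$ inside the given ball, such that
\[
\sum_P\mu(P^L)^\kappa\1_{2O_P}\le C(L,\kappa,\delta).
\]
\end{lemma}

\begin{proof}
Fix two disjoint open balls of radius $\delta c_P/2$ inside the given ball, and let $4O_P$ be one with the smaller measure. Then $\mu(4O_P)\le\mu(P^L)/2$. If $v\in2O_P\cap\tilde P$ and $(L+1)c_{\tilde P}\le\delta c_P/4$, then $\tilde P^L\subset4O_P$, so $\mu(\tilde P^L)\le\mu(P^L)/2$. For fixed $v$, at most one cube of each size has $v\in2O_P$. The sum therefore splits into boundedly many series, each dominated by $\sum_{j\ge0}2^{-j\kappa}$.
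\end{proof}

\section{Proof of the main theorem}\label{s:main}

\subsection{Main estimates on $Q$}

For a probability measure $\mu$ on $\R^3$, let
\[
\cM_\mu(v)=\sup_{c>0}\frac{\mu(B_c(v))^{1/2}}c .
\]
Fix $\alpha\in[1/2,1)$ with $\alpha>s$. Constants may depend on $\alpha$ and on the kernel. A Lipschitz function $\Phi:\R^3\to[-1,1]$ is a \emph{multiplier} if, for some probability measure $\mu$,
\begin{equation}\label{e:mult}
|\Phi(v)-\Phi(z)|\le|v-z|^\alpha\big(\cM_\mu(v)^\alpha+\cM_\mu(z)^\alpha\big)\qquad\text{for all }v\ne z .
\end{equation}
The next proposition concerns functions of $v$ only. It is proved in Section \ref{s:Q}.

\begin{proposition}\label{p:Q}
There is $\eps_0\in(0,1/2]$ such that the following hold for every Schwartz function $f\ge0$ and every $\Psi=1+\eps_0\Phi$ with $\Phi$ a multiplier. The constants do not depend on $f$ or $\Phi$.
\begin{enumerate}[(i)]
\item Let $n\ge2$, let $m$ be sufficiently large depending on $n$, and let $F=\vv^mf$. There are $A,C_1\ge1$ such that
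\[
n\int\Psi F^{n-1}\vv^mQ(f,f)\dd v+\frac18D_f(F^{n/2})\le C_1\iint_{|v-w|\le A\ww}|v-w|^\gamma f(w)F(v)^n\dd v\dd w .
\]
\item If $m\ge0$, $k>0$, and $h=(f-k\vv^{-m})_+$, then
\[
2\int\Psi hQ(f,f)\dd v+\frac38D_f(h)\le C_m\iint|v-w|^\gamma f(w)\big(h(v)^2+k\langle v-w\rangle^2h(v)\big)\dd v\dd w .
\]
\item For every $\delta>0$ there are $\eps\in(0,1/10)$ and $C$ with the following property. Let $\cA_P=\{w:c_P/4\le\eps|w-v_P|\le4c_P\}$, and let $\Gamma_P\subset P$ be any sets with $|\Gamma_P|\ge2^{-21}|P|$. Then, for all $u$, $w$, and $R_0>0$,
\[
\int_{|v-w|\le R_0}|v-w|^\gamma u^2\dd v\le\delta\cD_w(u)+C\sum_{P:\ w\in\cA_P,\ c_P\le R_0}c_P^\gamma\int_{\Gamma_P}u^2\dd v .
\]
\item Fix $n_0>\max\{2,3/(3+\gamma)\}$. Let $\Lambda\ge1$, $\tau>0$, $0<\vt_0\le1/2$, and $H=B_{2\Lambda}\cap\{u\ge\tau\}$. Then
\[
\int_{B_\Lambda\cap\{u\ge2\tau\}}\int_{B_\Lambda}|v-w|^\gamma f(w)\dd w\dd v\lesssim\vt_0^{2s}\tau^{-2}D_f(u)+\vt_0^{-2}\Lambda^4\|f\|_{L^{2n_0}}|H|^{1+\frac1{2n_0}} .
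\]
\end{enumerate}
\end{proposition}

\subsection{The $L^n$ estimate}

We isolate the property of $f$ that the argument uses.

\begin{proposition}\label{p:Ln}
Let $f$ be a smooth solution on $[0,T)$. Let $\kappa>0$, let $\lambda(t)>0$ be locally bounded, and let $V(t,x)\ge0$ satisfy $\int_\Omega V^4\dd x\le\lambda$. Let $\pi=\pi_{t,x}$ and $\tilde\pi=\tilde\pi_{t,x}$ be probability measures on $\R^3$. Suppose that, for every $L\ge1$ and all $t$, $x$, $P$,
\begin{equation}\label{e:hyp}
c_P^\gamma\int_{P^L}\1_{\{c_P\le L\ww\}}f\dd w\le C_L\Big(\lambda\,\pi(P^L)^\kappa+\hat c_P^{3/4}\eta_P^{\alpha-1/2}\,V\,\tilde\pi(P^L)^{1/4}\Big).
\end{equation}
Then \eqref{e:Ln} holds with this $\lambda$, and without the term $Ct$ if $\Omega=\R^3$.
\end{proposition}

\begin{proof}
Take $n,m,A,C_1$ as in Proposition \ref{p:Q}(i). Take $\eps$ from part (iii) with $\delta=1/(8C_1)$, and let $L=\max\{A,5/\eps\}$. Implicit constants may depend on all of these. Set
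\[
G=(\vv^mf)^n,\qquad Y(t)=\iint G\dd v\dd x,\qquad \nu_P(t,x)=c_P^\gamma\int_{\cA_P}\1_{\{c_P\le A\ww\}}f\dd w .
\]
Then $\nu_P$ is bounded by the left side of \eqref{e:hyp}. Fix $I=[t_0,t_1]\subset[0,T)$, with $|I|\le1$ on the torus, and let $J=\int_I\lambda$.

\medskip
\textbf{Step One: choosing the sets $\Gamma_P$.} Let $\mu$ be a probability measure with
\begin{equation}\label{e:mu}
\mu\ge\frac12\delta_0+\frac1{2J}\int_I\int_\Omega V^4\,\tilde\pi_{t,x}\dd x\dd t,
\end{equation}
and put $a_P=\eta_P^{\alpha-1/2}\mu(P^L)^{1/4}$. Apply Lemma \ref{l:light} to $\mu$ and the balls inscribed in the cubes. This gives balls $O_P$ of radius $c_P/16$, independent of $(t,x)$, with $2O_P\subset P$. For each $(t,x)$, apply the lemma again, to $\pi_{t,x}$ and the balls $O_P$. This gives balls $O_P'(t,x)\subset O_P$ of radius $c_P/128$. We have
\begin{equation}\label{e:light}
\sum_Pa_P\1_{2O_P}\lesssim1,\qquad\sum_P\pi(P^L)^\kappa\1_{O_P'}\lesssim1 .
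\end{equation}
Let $k_P(t,x)$ be a median of $G(t,x,\cdot)$ on $O_P'$, and set
\[
\Gamma_P=\{v\in O_P':G\le k_P\},\qquad G_P(t,x)=\int_{\Gamma_P}G\dd v\le k_Pc_P^3 .
\]
These choices can be made measurably. Both $\Gamma_P$ and $O_P'\cap\{G\ge k_P\}$ have measure at least $2^{-21}c_P^3$. Lemma \ref{l:serre} therefore gives
\begin{equation}\label{e:strichartz}
\|\hat c_P^{3/4}G_P\|_{L^{4/3}(I\times\Omega)}\lesssim M_{O_P}.
\end{equation}

Now use Proposition \ref{p:Q}(i), followed by (iii) with $u=G^{1/2}$ and $R_0=A\ww$. The dissipation terms cancel. Hence, at each $(t,x)$ and for every multiplier $\Phi$,
\begin{equation}\label{e:onesided}
\int(1+\eps_0\Phi)\cT G\dd v\le C\sum_P\nu_PG_P .
\end{equation}
Let $X=\int_I\int_\Omega\sum_P\nu_PG_P\dd x\dd t$. If $v\in P$ and $w\in\cA_P$, then $|v-w|\approx c_P$. Thus $\sum_P\nu_P\1_P(v)\lesssim\int|v-w|^\gamma f(w)\dd w$, and $X$ is finite.

\medskip
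\textbf{Step Two: summing the divergences.} Consider a finite sum
\[
\Phi=\sum_P\sum_{i=0}^3\pm\,a_P\psi_{O_P,i}
\]
with arbitrary signs. By \eqref{e:light}, $|\Phi|\lesssim1$. For $v\in P$ we have $\mu(P^L)^{1/2}\lesssim c_P\cM_\mu(v)$. Since $|v|\le2|v_P|$ and $\mu\ge\delta_0/2$, we also have $\eta_P\lesssim c_P\cM_\mu(v)$. Therefore $a_P\lesssim(c_P\cM_\mu(v))^\alpha$ on $P$. Only the cubes containing $v$ or $z$ contribute to $\Phi(v)-\Phi(z)$, so
\[
|\Phi(v)-\Phi(z)|\lesssim\big(\cM_\mu(v)^\alpha+\cM_\mu(z)^\alpha\big)\sum_{c\in2^{\mathbb Z}}c^\alpha\min\Big\{1,\frac{|v-z|}c\Big\}.
\]
The last sum is $\lesssim|v-z|^\alpha$. Hence $\Phi/C_2$ is a multiplier, with $C_2$ independent of the signs and of the family of cubes.

Inequality \eqref{e:onesided} holds at each point separately, so the signs may depend on $(t,x)$. Choosing them optimally and exhausting the cubes, we get
\[
\int\cT G\dd v+\frac{\eps_0}{C_2}\sum_P\sum_{i=0}^3a_P\Big|\int\psi_{O_P,i}\cT G\dd v\Big|\le C\sum_P\nu_PG_P .
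\]
Integrate in $t$ and $x$, and use \eqref{e:light} for the initial terms in $M_{O_P}$. The result is
\begin{equation}\label{e:YM}
\sup_IY+\sum_Pa_PM_{O_P}\lesssim Y(t_0)+X .
\end{equation}

\medskip
\textbf{Step Three: closing the estimate.} By \eqref{e:mu},
\[
\big\|\eta_P^{\alpha-1/2}V\tilde\pi(P^L)^{1/4}\big\|_{L^4(I\times\Omega)}\le(2J)^{1/4}a_P .
\]
Insert \eqref{e:hyp} into the definition of $X$. For the first term use \eqref{e:light}, and for the second use H\"older's inequality and \eqref{e:strichartz}. With \eqref{e:YM}, this gives
\[
X\lesssim J\sup_IY+J^{1/4}\sum_Pa_PM_{O_P}\lesssim(J+J^{1/4})(Y(t_0)+X).
\]
Thus there is $J_0>0$ such that $J\le J_0$ implies $X\le Y(t_0)$, and so $\sup_IY\lesssim Y(t_0)$. The interval $[0,t]$ can be divided into at most $1+J_0^{-1}\int_0^t\lambda$ intervals with $J\le J_0$. On the torus, at most $t$ more cuts ensure that $|I|\le1$. Iteration proves \eqref{e:Ln}.
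\end{proof}

\subsection{From $L^n$ to $L^\infty$}

\begin{proposition}\label{p:DG}
Let $f$ be a smooth solution on $[0,T)$, with $T<\infty$. If $\sup_{t<T}\|f(t)\|_{L^{n,m}}<\infty$ for all $2\le n<\infty$ and all $m$, then \eqref{e:bounded} holds.
\end{proposition}

\begin{proof}
By restarting at a later time, we may assume that $T\le1$. Fix $m$ and $k\ge\max\{1,\|\fin\|_{L^{\infty,m}}\}$. Let $k_j=(2-2^{-j})k$ and $h_j=(f-k_j\vv^{-m})_+$, so that $h_j(0)=0$. On the set of all $(t,x,v,w)$, define
\[
\dd\mathsf N=\vv^{m+2}f(v)^2\ww^2f(w)|v-w|^\gamma\dd w\dd v\dd x\dd t,\qquad
\Theta=\vv+\ww+f(v)+\|f(t,x,\cdot)\|_{L^{2n_0}} ,
\]
and let $U_j=\mathsf N(\{h_j(v)>0\})$.

\medskip
\textbf{Step One: $\Theta$ has finite moments of every order under $\mathsf N$.} By the choice of $n_0$,
\[
\int\ww^Nf(w)|v-w|^\gamma\dd w\lesssim\vv\|\ww^{N+5}f\|_{L^{n_0}_w}.
\]
So, after integration in $v$ and $w$, $\Theta^N\dd\mathsf N$ is bounded by a finite sum of products. In each product, one factor has the form $\int\vv^{m'}f^{n'}\dd v$ with $n'\ge2$, and it lies in $L^\infty_tL^a_x$ for every $1\le a<\infty$. The other factors are weighted $L^{n_0}_v$ or $L^{2n_0}_v$ norms of $f$, and they lie in $L^\infty_tL^a_x$ for all large finite $a$. H\"older's inequality proves the claim. In particular,
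\begin{equation}\label{e:tail}
\mathsf N(\{\Theta>\Lambda\})\le C_N\Lambda^{-N}\quad\text{for all }N,\qquad\text{and}\qquad U_0\le k^{-1}\int\Theta^{m+1}\dd\mathsf N\le C/k .
\end{equation}
From here on, constants are independent of $j$, $k$, and $\Lambda\ge1$.

\medskip
\textbf{Step Two: the energy inequality.} Where $h_j>0$, we have $h_j\le f$ and $k_j\le\vv^mf$. The right side of Proposition \ref{p:Q}(ii), with $k_j$ in place of $k$, therefore has integral $\lesssim U_j$ over $(t,x)$. Let $O=B_{2\Lambda}$. A fixed multiple of $\sum_i\pm\psi_{O,i}$ is a multiplier, with $\mu=\delta_0$. We choose the signs at each $(t,x)$ as before and obtain, for $G=h_j^2$,
\begin{equation}\label{e:energy}
\sup_t\iint h_j^2\dd v\dd x+\iint D_f(h_j)\dd x\dd t+M_O\lesssim U_j .
\end{equation}
Let $\tau=2^{-j-2}\langle\Lambda\rangle^{-m}$ and $H(t,x)=B_{2\Lambda}\cap\{h_j\ge\tau\}$. By \eqref{e:energy} and Lemma \ref{l:serre},
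\[
\iint|H|\dd x\dd t\lesssim\tau^{-2}U_j,\qquad\iint|H|^2\dd x\dd t\lesssim\Lambda^2\tau^{-8/3}U_j^{4/3}.
\]
Interpolation gives $\iint|H|^{1+1/(2n_0)}\dd x\dd t\lesssim\Lambda\tau^{-3}U_j^{1+1/(6n_0)}$.

\medskip
\textbf{Step Three: the iteration.} On $\{\Theta\le\Lambda\}$, the density of $\mathsf N$ is at most $\Lambda^{m+6}f(w)|v-w|^\gamma$, and $h_{j+1}(v)>0$ implies $h_j(v)\ge2\tau$. Proposition \ref{p:Q}(iv), Step Two, and \eqref{e:tail} yield
\[
U_{j+1}\le C8^j\Lambda^{4m+12}\Big(\vt_0^{2s}U_j+\vt_0^{-2}U_j^{1+\frac1{6n_0}}\Big)+C_N\Lambda^{-N}.
\]
Let $\delta=s/(24n_0)$. If $0<U_j\le1$, choose $\vt_0=\frac12U_j^{1/(24n_0)}$, $\Lambda=U_j^{-\delta/(4m+12)}$, and $N$ large. Then $U_{j+1}\le C8^jU_j^{1+\delta}$. For large $k$, \eqref{e:tail} makes $U_0$ so small that $U_j\to0$. By \eqref{e:energy}, $f\le2k\vv^{-m}$.
\end{proof}

\subsection{Proofs of the results in the introduction}

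We may assume that $f$ has positive total mass. Where a density that we normalize vanishes, we take the resulting probability measure to be $\delta_0$. On the domain of integration in \eqref{e:hyp},
\begin{equation}\label{e:wlarge}
\ww\gtrsim_L\max\{1,c_P,|v_P|\}=c_P/\eta_P .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $g(t,x)=\|\ww^\ell f\|_{L^r_w}$ and $\pi=\tilde\pi=g^{-r}(\ww^\ell f)^r\dd w$. By H\"older's inequality and \eqref{e:wlarge}, the left side of \eqref{e:hyp} is at most a constant times
\[
c_P^{d-\ell}\eta_P^\ell\,g\,\pi(P^L)^{1/r}\le\hat c_P^{3/q}\eta_P^{d-3/q}\,g\,\pi(P^L)^{1/r}.
\]
On the torus we used $\eta_P\le\hat c_P$. Put $\kappa=1/r-1/q$. If $q=\infty$, then \eqref{e:hyp} holds with $V=0$.

If $q<\infty$, then \eqref{e:adm} allows us to choose $\alpha\in[1/2,1)$ with $s<\alpha\le(dq-1)/4$. Let $V=g^{q/4}\lambda^{1-q/4}$. Since $q/p=q-3$, we have $\int V^4\dd x=\lambda$. As $\eta_P\le1$ and $\pi(P^L)\le1$, the last display is bounded by
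\[
\big(\lambda\,\pi(P^L)^\kappa\big)^{1-4/q}\big(\hat c_P^{3/4}\eta_P^{\alpha-1/2}V\pi(P^L)^{1/4}\big)^{4/q}.
\]
Young's inequality gives \eqref{e:hyp}. Propositions \ref{p:Ln} and \ref{p:DG} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:density}]
Case (a) is Theorem \ref{t:main} with $r=1$ and $q=3/\gamma$. For the other cases, let $e=\int\vv^2f\dd v$, whose integral $E$ over $\Omega$ is conserved.

In case (b) we verify \eqref{e:hyp} directly, with $\kappa=1$ and
\[
\pi=\rho^{-1}f\dd w,\qquad\tilde\pi=e^{-1}\ww^2f\dd w,\qquad V=\rho^{3/4}e^{1/4},\qquad\lambda=1+(1+E)\|\rho\|_{L^\infty_x}^3 .
\]
If $c_P\le1$, the left side is at most $\lambda\pi(P^L)$. If $c_P>1$, the integral in \eqref{e:hyp} is bounded by $\rho$ and, in view of \eqref{e:wlarge}, by $C_L(\eta_P/c_P)^2e\,\tilde\pi(P^L)$. The left side is then $\lesssim c_P^{\gamma-1/2}\eta_P^{1/2}V\tilde\pi(P^L)^{1/4}$. Our conditions on $\gamma$ give $c_P^{\gamma-1/2}\le\hat c_P^{3/4}$, so Propositions \ref{p:Ln} and \ref{p:DG} apply.

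In case (c), let $q=8/(3+\gamma)\ge4$ and take $r<q$ close to $q$. Then $dq=8-3q/r$ is close to $5$, so the triple is admissible, and $\ell r<2$. Since $f$ is bounded,
\[
\|\vv^\ell f\|_{L^r_v}^r\lesssim\int\vv^{\ell r}f\dd v\lesssim\min\{e,e^{(3+\ell r)/5}\},
\]
where for $e\ge1$ we split the integral at $\vv=e^{1/5}$. Because $(3+\ell r)/5=r/q$, we get $\|\vv^\ell f\|_{L^r_v}^q\lesssim e$. Thus $\lambda$ is bounded, and Theorem \ref{t:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cont}]
In all cases \eqref{e:bounded} holds. For $\gamma<0$, on either domain, a classical solution continues while $\int\|f\|_{L^{\infty,3+\gamma}}\dd t$ is finite \cite[Theorem 1.3]{GHS}.

Let $\gamma\ge0$, $\gamma+2s\le2$, and $\Omega=\T^3$. By \eqref{e:bounded}, the mass, energy, and entropy densities are bounded above. The lower bounds of \cite{HSTlower} depend only on the data and on these upper bounds, and give $\inf\rho>0$ on $[T/2,T)\times\T^3$. By \cite[Theorem 1.2]{IS}, all weighted derivatives of $f$ then remain bounded as $t\to T$. Hence $f(T)$ is a Schwartz function with positive mass density. The local existence theorem of \cite{LLX} applies to such data.
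\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Ln}]
Take $q=n$ and $r<n$ close to $n$. The triple is admissible, $p=n/(n-3)$, and $\lambda\lesssim\|f\|_{L^{n,m}}^p$ for large $m$. A continuity argument in \eqref{e:Ln} gives
\begin{equation}\label{e:uniform}
\|f(t)\|_{L^{n,m}}\lesssim\|\fin\|_{L^{n,m}}\qquad\text{for }t<\min\{T,T_0\},
\end{equation}
provided $c$ is small. Thus $\lambda$ is bounded, and (i) follows.

For (ii), approximate $\fin$ in $L^{n,m}$ by positive Schwartz functions. For $\gamma<0$, such data give local smooth solutions, which remain smooth and can be continued while the $L^{\infty,m}$ norms are finite \cite{HST,HW,HSTrough}. By (i), after decreasing $c$, these solutions $f_j$ exist on $[0,T_0]$ and obey \eqref{e:uniform}. Pass to a weak-$*$ limit $f$.

For $\varphi\in C_c^\infty(\R^3)$, \eqref{e:weak} reads $\int Q(f,f)\varphi\dd v=\iint f(v)f(w)A_\varphi(v,w)\dd v\dd w$, and this defines $Q(f,f)$ as a distribution. Taylor's formula and symmetry about the axis $v-w$ give $|A_\varphi|\lesssim\|\varphi\|_{C^2}|v-w|^{\gamma+1}\langle v-w\rangle$. Hence $\vv^{-m}\ww^{-m}A_\varphi\in L^{n/(n-1)}(\R^6)$. Since $n\ge4$, it follows that $\cT f_j$ is bounded in $L^2_{t,x}H^{-4}_v$, while $f_j$ is bounded in $L^2$. By the averaging lemma of \cite{DL}, $\int f_j\psi\dd v$ converges strongly in $L^2_{t,x}$ for each $\psi\in C_c^\infty(\R^3)$. We approximate $\vv^{-m}\ww^{-m}A_\varphi$ in $L^{n/(n-1)}$ by finite sums of tensor products and pass to the limit in the weak form of \eqref{e:boltzmann}, including its initial term.
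\end{proof}

\section{Estimates on $Q$: the proof of Proposition \ref{p:Q}}\label{s:Q}

\subsection{Testing against a multiplier}

\begin{lemma}\label{l:mult}
There is $C_0$ such that, for every multiplier $\Phi$ and all $u$ and $w$,
\[
\Big|\int u^2(\Phi'-\Phi)\dd\Sigma_w\Big|+\int u^2(\Phi'-\Phi)^2\dd\Sigma_w\le C_0\big(\cD_w(u)+\cN_w(u)\big).
\]
\end{lemma}

\begin{proof}
Call the first integral $\mathcal I$. By \eqref{e:regular}, $\mathcal I=\int u'^2(\Phi''-\Phi')\cos^{3+\gamma}\vt\dd\Sigma_w$. Adding the two expressions,
\[
2\mathcal I=\int\Big[(u^2-u'^2)(\Phi'-\Phi)+u'^2(\Phi''-\Phi)+(\cos^{3+\gamma}\vt-1)u'^2(\Phi''-\Phi')\Big]\dd\Sigma_w .
\]
Let $\mu$ be as in \eqref{e:mult}, and put $E(z,\vt)=\min\{1,\vt(1+|z-w|\cM_\mu(z))\}^{2\alpha}$. The three points $v,v',v''$ lie at distance $\approx R$ from $w$, with $|v-v'|\le R\vt$ and $|v-v''|\le R\vt^2$. Hence
\[
(\Phi'-\Phi)^2+|\Phi''-\Phi|+\vt^2\lesssim\sum_{z\in\{v,v',v''\}}E(z,\vt).
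\]
Also, $|u^2-u'^2||\Phi'-\Phi|\le(u'-u)^2+(u^2+u'^2)(\Phi'-\Phi)^2$. The left side of the lemma is therefore
\[
\lesssim\cD_w(u)+\sum_z\int(u^2+u'^2)E(z,\vt)\dd\Sigma_w .
\]
Since $E\le1$, we can replace $u^2+u'^2$ by $Cu(z)^2$, at the cost of $C(u'-u)^2+C(u''-u')^2$. By \eqref{e:regular}, this cost integrates to $\lesssim\cD_w(u)$, and the three resulting integrals are comparable to the one with $z=v$. As $\alpha>s$,
\[
\int u^2E(v,\vt)\dd\Sigma_w\lesssim\int|v-w|^\gamma\big(1+|v-w|\cM_\mu(v)\big)^{2s}u^2\dd v .
\]
Lemma \ref{l:hardy} finishes the proof.
\end{proof}

We now fix $\eps_0=\min\{1/2,1/(8C_0)\}$, so that $1/2\le\Psi\le3/2$. Let $F\ge0$, $n\ge2$, and $u=F^{n/2}$. The arithmetic-geometric mean inequality gives $nFF'^{n-1}\le2uu'+(n-2)u'^2$. Consequently,
\[
nF(\Psi'F'^{n-1}-\Psi F^{n-1})\le u^2(\Psi'-\Psi)+(n-1)(\Psi'u'^2-\Psi u^2)-\Psi'(u'-u)^2 .
\]
By \eqref{e:regular}, $\int(\Psi'u'^2-\Psi u^2)\dd\Sigma_w=\int\Psi u^2(\cos^{-3-\gamma}\vt-1)\dd\Sigma_w\lesssim\cN_w(u)$. Together with Lemma \ref{l:mult}, this gives
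\begin{equation}\label{e:basic}
n\int F(\Psi'F'^{n-1}-\Psi F^{n-1})\dd\Sigma_w\le-\frac38\cD_w(u)+Cn\,\cN_w(u).
\end{equation}

\subsection{The weighted estimate: the proof of Proposition \ref{p:Q}(i)}

Let $u=F^{n/2}$, $Z=FF'^{n-1}$, and $W=\langle v'\rangle^m/\vv^m$. We will use
\begin{equation}\label{e:Z}
Z\le u^2+u'^2,\qquad|Z-u^2|\le|u'^2-u^2|,\qquad u^2\le4Z+4(u'-u)^2 .
\end{equation}
The first two hold because $Z$ lies between $u^2$ and $u'^2$. For the third, distinguish the cases $u'\ge u/2$ and $u'<u/2$. By \eqref{e:weak} and \eqref{e:basic},
\begin{equation}\label{e:start}
n\int\Psi F^{n-1}\vv^mQ(f,f)\dd v\le\int f(w)\Big[-\frac38\cD_w(u)+Cn\,\cN_w(u)+n\int\Psi'Z(W-1)\dd\Sigma_w\Big]\dd w .
\end{equation}
Below, $C$ and $c$ are independent of $m$, while $C_m$ may depend on $n$ and $m$. We assume that $m>2+4/(1-\alpha)$, and in particular $m>10$.

\medskip
\textbf{Step One: expanding the weight.} Write $\omega'=\cos\vt\,\omega+\sin\vt\,\mathbf e$ with $\mathbf e\perp\omega$. Then
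\[
\langle v'\rangle^2=\cos^2\vt\,\vv^2+\sin^2\vt\,\ww^2+2R\sin\vt\cos\vt\;\mathbf e\cdot v,\qquad R|\mathbf e\cdot v|\le|v\times w| .
\]
Put $\tau=\sin\vt$, $K=\ww/\vv$, and $y=\tau K$. We obtain $W=(\cos^2\vt+2\zeta y+y^2)^{m/2}$, where $|\zeta|\le\cos\vt$ and $\zeta$ is odd in $\mathbf e$. Let $0<y_0<1$. For $y\le y_0$ we use Taylor's formula, and for $y>y_0$ we use $W\le(1+y)^m\le2y^m+C_m$. This gives
\begin{equation}\label{e:W}
W-1\le-(1-\cos^m\vt)+\mathcal O+2y^m+C_{m,y_0}y^2,\qquad\mathcal O=m\cos^{m-2}\vt\;\zeta y\1_{\{y\le y_0\}} .
\end{equation}

\medskip
\textbf{Step Two: the negative term.} For $\vt\ge m^{-1/2}$ we have $1-\cos^m\vt\ge1-e^{-1/2}$, and $\int_{\vt\ge m^{-1/2}}\beta\dd\omega'\approx m^s$. By \eqref{e:Z},
\begin{equation}\label{e:povzner}
n\int\Psi'Z(1-\cos^m\vt)\dd\Sigma_w+\frac18\cD_w(u)\ge cm^s\cN_w(u).
\end{equation}

\medskip
\textbf{Step Three: the odd term.} By symmetry, $\int\Psi u^2\mathcal O\dd\Sigma_w=0$. For $\delta>0$, \eqref{e:Z} and Young's inequality give
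\[
|\Psi'Z-\Psi u^2||\mathcal O|\le(\delta+2my_0)(u'-u)^2+\delta u^2(\Phi'-\Phi)^2+3\delta^{-1}u^2\mathcal O^2 ,
\]
and also $u^2\mathcal O^2\le4m^2y^2Z+4m^2y_0^2(u'-u)^2$. We choose $\delta$ small depending on $n$, and then $y_0$ small. By Lemma \ref{l:mult},
\begin{equation}\label{e:odd}
n\Big|\int\Psi'Z\mathcal O\dd\Sigma_w\Big|\le\frac18\cD_w(u)+\cN_w(u)+C_m\int y^2Z\dd\Sigma_w .
\end{equation}

\medskip
\textbf{Step Four: the remainders.} Let $\cN=\int f(w)\cN_w(u)\dd w$. By \eqref{e:start}--\eqref{e:odd}, the left side of (i) is at most
\begin{equation}\label{e:rem}
(Cn-cm^s)\cN+\int f(w)\int(3ny^m+C_my^2)Z\dd\Sigma_w\dd w .
\end{equation}
We have $y^m\le\tau^6K^m$. Moreover, if $A_0$ is large depending on $C_m$, then
\[
C_my^2\le\tau^{2\alpha}+\tau^6K^m+A_0^3\tau^2\1_{\{K\ge1/A_0\}} .
\]
This is clear for $K\le A_0$. If $K>A_0$ and $C_my^2>\tau^{2\alpha}$, then $\tau^4>(C_mK^2)^{-2/(1-\alpha)}$, and our condition on $m$ gives $\tau^4K^{m-2}\ge C_m$.

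Three kinds of terms are left in \eqref{e:rem}. By \eqref{e:Z} and \eqref{e:regular}, the one with $\tau^{2\alpha}$ is at most $C\cN$. Next, $f(w)K^mF(v)=f(v)F(w)$, so
\[
\int f(w)\int\tau^6K^mZ\dd\Sigma_w\dd w\le\int f(v)\iint\tau^6\big(F(w)^n+F(v')^n\big)B\dd\sigma\dd w\dd v\le C\cN .
\]
Here we used \eqref{e:singular} and $\tau^{3-\gamma}\le\tau^2$. For large $m$, both contributions are absorbed by the first term of \eqref{e:rem}. Finally, $K\ge1/A_0$ implies $|v'-w|\le|v-w|\le2A_0\ww$. By \eqref{e:Z} and \eqref{e:regular}, the last term is bounded by the right side of (i) with $A=2A_0$. \qed

\subsection{Truncations: the proof of Proposition \ref{p:Q}(ii)}

Let $\phi=\vv^{-m}$ and $\varphi=\Psi h$. In \eqref{e:weak}, write $f(v)=h-(k\phi-f)_++k\phi$. The part containing $h$ is bounded by \eqref{e:basic} with $n=2$. The second part is nonpositive, because $\varphi=0$ wherever $k\phi>f$, and $\varphi'\ge0$. For the third, \eqref{e:regular} gives
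\[
\int\phi(\varphi'-\varphi)\dd\Sigma_w=\int\varphi'\big(\phi-\phi'\cos^{3+\gamma}\vt\big)\dd\Sigma_w .
\]
The bracket equals $\nabla\phi(v')\cdot(v-v')+O\big((1+R^2)\vt^2\big)$. The linear term cancels under $v\mapsto2v'-v$. By \eqref{e:regular} again, the rest is $\lesssim\int|v-w|^\gamma\langle v-w\rangle^2h\dd v$. \qed

\subsection{Thick sets: the proof of Proposition \ref{p:Q}(iii)}

Let $0<\vt_0\le1/2$ and $Z_0=\int_{\vt\ge\vt_0}\beta\dd\omega'\approx\vt_0^{-2s}$. Consider the random step $v\mapsto v'$ in which $\omega'$ has law $Z_0^{-1}\beta\1_{\{\vt\ge\vt_0\}}\dd\omega'$. Let $\cK(v,\dd z)$ be the law after two steps, both with partner $w$. By \eqref{e:regular}, one step sends the measure $|v-w|^\gamma\dd v$ to a measure at most four times as large. Hence, for any set $\Gamma$,
\begin{equation}\label{e:twostep}
\begin{split}
\iint|v-w|^\gamma(u(z)-u(v))^2\cK(v,\dd z)\dd v&\le10Z_0^{-1}\cD_w(u),\\
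\iint|v-w|^\gamma\1_\Gamma(z)u(z)^2\cK(v,\dd z)\dd v&\le16\int_\Gamma|z-w|^\gamma u^2\dd z .
\end{split}
\end{equation}

After two steps, $z=w+R(\omega\cdot\omega_1)(\omega_1\cdot\omega_2)\omega_2$, where $(\omega_1,\omega_2)$ has a density on $\bbS\times\bbS$. For fixed $\omega_2$, the radius is a nonconstant analytic function of $\omega_1$. Thus $\cK(v,\cdot)$ has a density $\mathsf k_v$, supported in $\{R/2\le|z-w|\le R\}$. All the $\mathsf k_v$ are obtained from one $L^1$ function by rigid motions and dilation by $R$.

Let $c\in2^{\mathbb Z}$ satisfy $\eps R/2<c\le\eps R$, and let $\bar{\mathsf k}_v$ be the result of averaging $\mathsf k_v$ over the dyadic cubes of side $c$. By continuity of translations in $L^1$, we have $\|\mathsf k_v-\bar{\mathsf k}_v\|_{L^1}\le2^{-22}$ once $\eps$ is small, depending only on $\vt_0$ and the kernel. Each cube of side $c$ that meets the support of $\mathsf k_v$ has $R/4\le|v_P-w|\le2R$, and so $w\in\cA_P$.

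Let $\Gamma$ be the union of the sets $\Gamma_P$ that appear in the statement. For $0<R\le R_0$, we have shown that $\cK(v,\Gamma)\ge2^{-21}-2^{-22}=2^{-22}$. It follows that
\[
2^{-22}u(v)^2\le2\int(u(z)-u(v))^2\cK(v,\dd z)+2\int_\Gamma u(z)^2\cK(v,\dd z).
\]
Integrate against $|v-w|^\gamma\dd v$, apply \eqref{e:twostep}, and take $\vt_0$ so small that $10\cdot2^{23}Z_0^{-1}\le\delta$. Since $|z-w|\approx c_P/\eps$ for $z\in P$ and $w\in\cA_P$, the claim follows. \qed

\subsection{Small sets: the proof of Proposition \ref{p:Q}(iv)}

If $v,w\in B_\Lambda$, then $v'\in B_{2\Lambda}$. If also $u(v)\ge2\tau$, then $v\in H$ and $1\le\tau^{-2}(u'-u)^2+\1_H(v')$. We average this over $\{\vt\ge\vt_0\}$, with $Z_0$ as above. The left side of (iv) is then at most
\[
Z_0^{-1}\tau^{-2}D_f(u)+\int_HZ_0^{-1}\int_{B_\Lambda}\int_{\vt\ge\vt_0}f(w)\1_H(v')B\dd\sigma\dd w\dd v .
\]
By Cauchy--Schwarz and \eqref{e:singular}, the integrand on $H$ is
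\[
\lesssim\Big(\int_{B_\Lambda}f(w)^2|v-w|^\gamma\dd w\Big)^{1/2}\Big(\vt_0^{-4}\int_H|v-w|^\gamma\dd w\Big)^{1/2}.
\]
The norm of $|\cdot|^\gamma$ in $L^{n_0/(n_0-1)}(B_{4\Lambda})$ is $\lesssim\Lambda^4$. H\"older's inequality therefore bounds this product by $C\vt_0^{-2}\Lambda^4\|f\|_{L^{2n_0}}|H|^{1/(2n_0)}$. \qed

\appendix

\section{A Hardy inequality}

The following estimate was used in Lemma \ref{l:mult}. For $\mu=\delta_z$ it is a fractional Hardy inequality with pole $z$. For general $\mu$ it is in the spirit of the Fefferman--Phong inequality \cite{Fefferman}. The exponent in the definition of $\cM_\mu$ reflects the fact that, for fixed $w$, collisions move $v$ along two-dimensional surfaces.

\begin{lemma}\label{l:hardy}
For every probability measure $\mu$ and all $u$ and $w$,
\[
\mathcal X:=\int|v-w|^{\gamma+2s}\cM_\mu(v)^{2s}u^2\dd v\lesssim\cD_w(u)+\cN_w(u),
\]
with a constant that depends only on the kernel.
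\end{lemma}

\begin{proof}
For $c\in2^{\mathbb Z}$ let $E_c=\{\cM_\mu>1/c\}$, so that $\cM_\mu^{2s}\approx\sum_cc^{-2s}\1_{E_c}$. Each point of $E_c$ is the center of a ball $O$ whose radius $a$ satisfies $a^2<c^2\mu(O)\le c^2$. Let $\varrho\ge c$. By Vitali's lemma, $E_c\cap B_\varrho(z)$ is covered by balls of radii $5a_i$, with $a_i<c$ and $\sum a_i^2\le c^2\mu(B_{2\varrho}(z))$. Hence $|E_c|\lesssim c^3$ and, for every plane $\Pi$,
\begin{equation}\label{e:content}
\mathcal H^2\big(\Pi\cap E_c\cap B_\varrho(z)\big)\lesssim c^2\mu(B_{2\varrho}(z)).
\end{equation}
The volume bound gives $\int_{B_\varrho(w)}\cM_\mu^{2s}\lesssim\varrho^{3-2s}$ for all $\varrho>0$. Since $\gamma>-3$, summing over dyadic shells shows that $\mathcal X<\infty$.

Let $\Lambda\ge1$, and recall that $R=|v-w|$. The scales $c>R/(4\Lambda)$ contribute at most $C\Lambda^{2s}\cN_w(u)$ to $\mathcal X$. For the other scales, let $S_c=\{\Lambda c\le|v'-v|<2\Lambda c\}$. When $R\ge4\Lambda c$ we have $\int\1_{S_c}\beta\dd\omega'\approx(R/(\Lambda c))^{2s}$, and so
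\[
c^{-2s}\int_{E_c\cap\{R\ge4\Lambda c\}}R^{\gamma+2s}u^2\dd v\lesssim\Lambda^{2s}\int_{S_c}(u'-u)^2\dd\Sigma_w+\Lambda^{2s}\int_{S_c}\1_{E_c}(v)u'^2\dd\Sigma_w .
\]
By \eqref{e:plane} and \eqref{e:content}, the last term is
\[
\lesssim\Lambda^{-2}c^{-2s}\int|v'-w|^{\gamma+2s}\mu(B_{4\Lambda c}(v'))u(v')^2\dd v' .
\]
The sets $S_c$ are disjoint, and
\[
\sum_cc^{-2s}\mu(B_{4\Lambda c}(v'))\le\sum_cc^{-2s}\min\{1,4\Lambda c\,\cM_\mu(v')\}^2\lesssim\Lambda^{2s}\cM_\mu(v')^{2s}.
\]
Summing over $c$, we find $\mathcal X\le C\Lambda^{2s}(\cD_w(u)+\cN_w(u))+C\Lambda^{2s-2}\mathcal X$. Since $s<1$, a large $\Lambda$ lets us absorb the last term.
\end{proof}

\end{document}
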